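# Smooth blow-up for energy-critical Schrödinger maps: stretched-exponential rates and quantized multi-bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jendrej, Xu, Yuan and Zhao constructed smooth equivariant Schrödinger maps $\mathbb R^2\to\mathbb S^2$ that concentrate one bubble at a quantized rate, indexed by an integer $L\ge1$. We show that these are not the only rates for smooth data. There are $H^\infty$ solutions, arbitrarily close to the ground state, that blow up at the rate $\exp(-(T-t)^{-a})$ for every small $a>0$. We also construct $H^\infty$ solutions without symmetry that blow up at any prescribed finite set of points, with an independently prescribed index $L$ at each point.

## 1. Introduction

We study
$$u_t=u\times\Delta u,\qquad u(t):\mathbb R^2\to\mathbb S^2. \tag{1.1}$$
Identify $\mathbb R^2$ with $\mathbb C$, and let $R_\Theta$ be the rotation by $\Theta$ about $e_3$. A map is *equivariant* if $u(e^{i\theta}x)=R_\theta u(x)$. The ground state is
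$$Q(x)=\frac{(2x,\,1-|x|^2)}{1+|x|^2}.$$
For $\mathbf p\in\mathbb S^2$, let $H^\infty_{\mathbf p}$ be the set of maps into $\mathbb S^2$ with $u-\mathbf p\in H^k$ for all $k$.

### Previous results

Put
$$\lambda_L(\tau)=\tau^L|\log\tau|^{-2L/(2L-1)}.$$
Merle, Raphaël and Rodnianski [1] constructed smooth equivariant solutions that concentrate $Q$ at the scale $c\lambda_1(T-t)$. Perelman [2] obtained the scales $(T-t)^\nu$, $\nu>3/2$, in Sobolev spaces of finite order. Jendrej, Xu, Yuan and Zhao [3, Theorem 1.1] obtained $c\lambda_L(T-t)$ for every $L\ge1$, from a set of smooth equivariant data near $Q$ of codimension $2L-1$ in a parametrized sense.

To my knowledge, these are all the known finite-time blow-up rates for (1.1). All these solutions are equivariant and have one bubble. Yin [4] constructed bubble towers in infinite time. Blow-up at several points is known for the harmonic map heat flow [5] and for the Landau–Lifshitz–Gilbert equation with positive damping [6], at the rate $\lambda_1$.

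### New results

**Theorem 1 (rates beyond the quantized family).** For every $\beta\in\mathbb R$ there is $a_0>0$ with the following property. Let $0<a<a_0$ and $\varepsilon>0$. There exist $T,c>0$, an equivariant solution $u\in C([0,T);H^\infty_{-e_3})$ of (1.1), and $u^*\in H^\infty_{-e_3}$ with $\|\nabla u^*\|_2<\varepsilon$, such that
$$\big\|\nabla\big(u(t)-R_{\Theta(t)}Q(\cdot/\lambda(t))-u^*\big)\big\|_2\to0\quad\text{as }t\uparrow T,$$
where
$$\lambda(t)=c\,e^{-(T-t)^{-a}},\qquad \Theta(t)=\beta\,(T-t)^{-a}.$$
Moreover, $u^*+e_3$ vanishes to infinite order at the origin.

Starting close to $T$, then rescaling and rotating, gives data within $\varepsilon$ of $Q$ in $\dot H^1$. Thus smooth data near $Q$ produce a continuum of rates, each faster than every rate in [1, 2, 3]. The phase can converge or wind infinitely often. The radiation is smooth, which is impossible for wave maps of equivariance degree at least two [7].

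**Theorem 2 (quantized multi-bubbles).** Let $\varphi\in H^\infty_{\mathbf p}$ be arbitrary, let $x_1,\dots,x_J$ be distinct points, and let $\varepsilon>0$. For each $j$ choose an integer $L_j\ge1$, a number $c_j>0$, a matrix $A_j\in O(2)$, and $O_j\in SO(3)$ with $O_j(-e_3)=\varphi(x_j)$. There exist $T>0$, a solution $u\in C([0,T);H^\infty_{\mathbf p})$ of (1.1), and a map $u^*$ such that
$$\Big\|\nabla\Big(u(t)-\sum_{j=1}^JO_jQ\Big(\frac{A_j(\cdot-x_j)}{c_j\lambda_{L_j}(T-t)}\Big)-u^*\Big)\Big\|_2\to0\quad\text{as }t\uparrow T.$$
Away from the $x_j$, $u(t)\to u^*$ smoothly. We have $\|u^*-\varphi\|_{H^1}<\varepsilon$, and $u^*=\varphi$ outside the balls $B(x_j,\varepsilon)$. Finally, with $r=|x-x_j|$ and some $C_j>0$,
$$|u^*(x)-\varphi(x_j)|=(C_j+o(1))\,r^{2L_j-1}|\log r|^{-1/(2L_j-1)}\quad\text{as }r\to0. \tag{1.2}$$

For $J=1$, $x_1=0$, $\varphi\equiv-e_3$ and identity matrices $A_1,O_1$, the solution is equivariant. This case gives the existence statement of [3].

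We do not address the codimension of the data, and we do not determine the optimal $a_0$.

### Method

We construct approximate solutions to infinite order and integrate from the blow-up time, in the tradition of [8, 9, 10, 2]. The stability step needs no symmetry or modulation theory, because the Hopf differential controls the growth of perturbations. Energies based on time derivatives are used as in [11]. The nonlocal equation for the scale in Section 5, and its truncation near the diagonal, are modelled on the heat-flow analysis in [12, 5]. The only result on (1.1) that we quote is the local theory.

### Conventions

Replacing $u(t,x)$ by $u(T-t,2x)$, we solve
$$\mathcal E(u):=u_t+\tfrac14u\times\Delta u=0$$
for small $t>0$, with blow-up as $t\downarrow0$. We fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Sections 4 and 5 are independent and have their own notation.

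## 2. From approximate to exact solutions

We use the following local theory [13, 14, 15]. Data in $H^\infty_{\mathbf p}$ generate a unique maximal solution, smooth in time with values in $H^\infty_{\mathbf p}$. It continues as long as $\|u-\mathbf p\|_{H^5}$ stays bounded.

The Hopf differential of $u$ is
$$\mathcal H(u)=|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u.$$
Its modulus is the difference of the squared singular values of $du$. Hence, for $X\perp u$, with summation over $j$,
$$\big|(X\cdot\partial_ju)\,((u\times X)\cdot\partial_ju)\big|\le\tfrac12|\mathcal H(u)||X|^2. \tag{2.1}$$

**Lemma 2.1.** Let $u,v$ be $C^1$ in time with values in $H^\infty_{\mathbf p}$, with $\mathcal E(u)=0$. If $w=u-v$ satisfies $\|w\|_{C^1}\le1$, then
$$\frac d{dt}\|w\|_2\le C\Big(\|\mathcal H(v)\|_\infty+(1+\|\nabla v\|_\infty)^2\|w\|_{C^1}\Big)\|w\|_2+\|\mathcal E(v)\|_2.$$

*Proof.* Put $m=(u+v)/2$ and $n=m/|m|$. Integration by parts gives
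$$\int w\cdot(u\times\Delta u-v\times\Delta v)=\int w\cdot(\partial_ju\times\partial_jv)=\int\det(w,\partial_jw,\partial_jm).$$
Since $w\cdot n=0$, the last integrand equals
$$|m|\,(w\cdot\partial_jn)((n\times w)\cdot\partial_jn)+\partial_j|m|\,\det(w,\partial_jw,n).$$
By (2.1) and $|m|^2=1-|w|^2/4$, this is $O\big(|w|^2(|\mathcal H(n)|+|\nabla w|^2)\big)$. Finally,
$$|\mathcal H(n)-\mathcal H(v)|\lesssim(1+\|\nabla v\|_\infty)^2\|w\|_{C^1}.\qquad\square$$

**Lemma 2.2.** Let $u$ be a solution, $k\ge2$, and $K=1+\|u-\mathbf p\|_{H^5}$. Put $X_k=D_t^{k-1}u_t$, where $D$ is the covariant derivative. Then
$$\|u-\mathbf p\|_{H^{2k}}\lesssim_k\|X_k\|_2+K^{C_k},\qquad
\frac d{dt}\|X_k\|_2\le(1+\|\mathcal H(u)\|_\infty)\|X_k\|_2+C_kK^{C_k}.$$

*Proof.* Consider a product of spatial derivatives of $u$ of orders $a_i$, with $1\le a_i\le2k-1$ and $\sum a_i\le2k+2$. Then $\sum(a_i-3)_+\le2k-4$. The Moser product inequality, applied to $(\nabla u,\nabla^2u,\nabla^3u)\in L^\infty$, bounds its $L^2$ norm by
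$$C K^{C}\|u-\mathbf p\|_{H^{2k-1}}. \tag{2.2}$$
Both $X_k-(-\frac14u\times)^k\Delta^ku$ and $u\cdot\Delta^ku$ are sums of such products, with coefficients polynomial in $u$. Interpolation gives the first assertion.

Put $\mathcal JX=D_jD_jX+|\nabla u|^2X-(X\cdot\partial_ju)\partial_ju$. Differentiating the equation gives $D_tX_1=-\frac14u\times\mathcal JX_1$, and hence
$$D_tX_k=-\tfrac14u\times\mathcal JX_k+F_k,$$
where $F_k$ collects the commutators.

The commutator $[D_t,\mathcal J]X$ is a sum of trilinear terms in $(u_t,\partial_ju,D_jX)$, $(D_ju_t,\partial_ju,X)$ and $(u_t,D_j\partial_ju,X)$. Count a time derivative as two spatial derivatives. Each term of $F_k$ then has total order $2k+2$, and each factor has order at most $2k-1$. So $F_k$ obeys (2.2), and interpolation gives $\|F_k\|_2\le\|X_k\|_2+CK^C$.

Now pair the equation with $X_k$. The first two terms of $\mathcal J$ contribute zero, and (2.1) bounds the third. $\square$

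**Proposition 2.3.** Let $\omega\in C^1(0,t_0]$ satisfy $\omega'>0$ and $\omega(0+)=0$. Suppose $U\in C^1((0,t_0];H^\infty_{\mathbf p})$ satisfies, for all $k,N$,
$$\|U-\mathbf p\|_{H^k}\lesssim_k\omega^{-C_k},\qquad\|\mathcal E(U)\|_2\lesssim_N\omega^N,\qquad\|\mathcal H(U)\|_\infty\lesssim1+\omega'/\omega.$$
Then for small $t>0$ there is a solution $u$ with $\|u-U\|_{H^k}\lesssim_{k,N}\omega^N$ for all $k,N$. It is equivariant if $U$ is.

*Proof.* Choose $B$ so large that, for small $t$ and maps within $\omega^B$ of $U$ in $H^5$, the growth coefficients in Lemmas 2.1 and 2.2 are at most $C(1+\omega'/\omega)$.

Define $t_n$ by $\omega(t_n)=2^{-n}$. Let $v_n=U$ for $t\le t_n$, and continue $v_n$ as an exact solution for $t\ge t_n$. We claim that, if $n_0$ is large, then for every $n\ge n_0$ the map $v_n$ exists on $(0,t_{n_0}]$ and satisfies $\|v_n-U\|_{H^5}\le\omega^B$ there.

This is trivial for $n=n_0$. Assume it for the indices below $n$, and consider times up to which it holds for $v_n$. Lemma 2.1 and Gronwall's inequality give
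$$\|v_n-v_{n-1}\|_2\lesssim_N2^{Cn}2^{-Nn}.$$
Lemma 2.2 bounds the $H^k$ norms of $v_n-\mathbf p$ and $v_{n-1}-\mathbf p$ by $C_k2^{C_kn}$ for $t\ge t_n$. Interpolating,
$$\|v_n-v_{n-1}\|_{H^k}\le C_{k,N}2^{-Nn},$$
with constants independent of $n$ and $n_0$. This difference vanishes for $t\le t_n$. Summing over the indices up to $n$,
$$\|v_n(t)-U(t)\|_{H^k}\le C_{k,N}\sum_{2^{-m}<\omega(t)}2^{-Nm}\le2C_{k,N}\,\omega(t)^N.$$
With $k=5$ and $N=B+1$, this strictly improves the assumed bound when $n_0$ is large. The claim follows by continuity and the local theory. The $v_n$ converge in every $H^k$ to the required solution. Equivariance follows from uniqueness. $\square$

## 3. The equivariant equation near the bubble

Put $s=|x|^2$. For a complex function $z(t,s)$ define
$$\mathbf U[z]=\frac{(2zx,\ |z|^2-s)}{D},\qquad D=s+|z|^2.$$
This map is smooth if $z$ is smooth and $z(t,0)\ne0$. Constants give bubbles: $\mathbf U[\lambda e^{i\Theta}]=R_\Theta Q(\cdot/\lambda)$.

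The stereographic coordinate of $\mathbf U[z]$ is $w=z/\bar x$. In this coordinate the flow is
$$iw_t+\partial\bar\partial w=\frac{2\bar w\,\partial w\,\bar\partial w}{1+|w|^2}.$$
Since $\partial w=z_s$ and $\bar\partial w=(sz_s-z)/\bar x^2$, it becomes
$$\mathcal N(z):=Pz+\mathcal R(z)=0,\qquad P=i\partial_t+s\partial_s^2,\qquad\mathcal R(z)=\frac{2\bar zz_s(z-sz_s)}{D}.$$
For general $z$, the residual $\mathcal E(\mathbf U[z])$ is the derivative of $\mathbf U$ in the direction $-i\mathcal N(z)$.

Let $\zeta(t)\neq0$ be smooth, and put
$$\lambda=|\zeta|,\qquad\rho=s+\lambda^2,\qquad b=\lambda^2/t,\qquad s_1=\lambda\sqrt t,\qquad\chi_1=\chi(s/s_1).$$
Note that $s_1/t=\lambda^2/s_1=b^{1/2}$.

We write $f=\mathcal O(g)$ on a region if, for all $j,k\ge0$ and $\epsilon>0$,
$$|\partial_t^j\partial_s^kf|\le C_{j,k,\epsilon}\,\lambda^{-\epsilon}t^{-j}\rho^{-k}g.$$
This notation includes all derivatives and ignores logarithms. We assume throughout that
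$$\zeta=\mathcal O(\lambda),\qquad\lambda\le t,\qquad|\zeta'|\gtrsim\lambda/t.$$

Define
$$\mathcal A=s\partial_s^2+\frac{2\lambda^2}\rho\partial_s=\frac{\rho^2}s\,\partial_s\,\frac{s^2}{\rho^2}\,\partial_s.$$
The linearization of $\mathcal N$ at $z$ is
$$\mathcal L\eta=i\eta_t+\mathcal A\eta+V_1\eta_s+V_2\eta+V_3\bar\eta,$$
where
$$V_1=\frac{2s(|z|^2-\lambda^2)}{D\rho}-\frac{4s\bar zz_s}D,\qquad
V_2=\frac{2s\bar zz_s(1+\bar zz_s)}{D^2},\qquad
V_3=\frac{2sz_s(z-sz_s)}{D^2}. \tag{3.1}$$
The formulas for $\partial w$ and $\bar\partial w$ also give
$$|\mathcal H(\mathbf U[z])|=8|V_3|. \tag{3.2}$$

Let $\mathcal A^{-1}g$ be the smooth solution of $\mathcal Af=g$ that vanishes at $s=0$. Then
$$\partial_s\mathcal A^{-1}g=\frac{\rho^2}{s^2}\int_0^s\frac{g(t,s')\,s'\,ds'}{(s'+\lambda^2)^2}.$$
For $k\ge0$, any weight $m(t)>0$, and bounded $s$,
$$g=\mathcal O(m\rho^k)\ \Longrightarrow\ \partial_s\mathcal A^{-1}g=\mathcal O(m\rho^k),\quad\mathcal A^{-1}g=\mathcal O(m\rho^{k+1}). \tag{3.3}$$
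For $s\le\lambda^2$, this follows by substituting $s'=\theta s$ before differentiating. For $s\ge\lambda^2$, differentiate directly and use $\int_0^s ds'/(s'+\lambda^2)\lesssim|\log\lambda|$.

The inner profile is
$$z_{\rm in}=\zeta-i\zeta'\mathcal A^{-1}1=\zeta-i\zeta'\lambda^2\Gamma(s/\lambda^2),$$
where
$$\Gamma(0)=0,\qquad\Gamma'(y)=\frac{(1+y)^2}{y^2}\Big(\log(1+y)-\frac y{1+y}\Big).$$
For large $y$, $\Gamma(y)=y(\log y-2)+O(\log^2y)$, and this expansion can be differentiated.

**Lemma 3.1 (gluing).** Let $2s_1\le s_*(t)\le t$, and let $b^{1/2}\le\vartheta(t)\le\lambda^{\epsilon_0}$ for some $\epsilon_0>0$. Suppose that $PZ=0$ and $Z_s=\mathcal O(\lambda/t)$ on $s_1\le s\le s_*$, and that
$$Z=\zeta-i\zeta's\big(\log(s/\lambda^2)-2\big)+\mathcal O(\vartheta s\lambda/t)\quad\text{on }s_1\le s\le2s_1. \tag{3.4}$$
Put $z_0=\chi_1z_{\rm in}+(1-\chi_1)Z$.

**(a)** On $s\le s_*$ we have $\partial_sz_0=\mathcal O(\lambda/t)$ and $\mathcal N(z_0)=\mathcal O(\vartheta\lambda/t)$.

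**(b)** Suppose $z-z_0=\mathcal O(\lambda^{1+\epsilon_1})$ and $\partial_s(z-z_0)=\mathcal O(\lambda^{1+\epsilon_1}/t)$ on $s\le s_*$, for some $\epsilon_1>0$. Then the coefficients (3.1) of $z$ satisfy
$$|V_2|+|V_3|\lesssim|\zeta'|\rho^{-1/2}+t^{-1}\quad\text{on }s\le s_*. \tag{3.5}$$

**(c)** If in addition $z$ is defined for all small $t,s$, with $|z_s|\lesssim s^{-1/4}$, then
$$\lim_{r\to0}\limsup_{t\to0}\|\nabla(\mathbf U[z]-\mathbf U[\zeta])\|_{L^2(|x|<r)}=0.$$

*Proof.* (a) On $s\le2s_1$ we have $z_0-z_{\rm in}=\mathcal O(\vartheta\rho\lambda/t)$. This gives the first bound. Therefore $z_0-\zeta=\mathcal O(\rho\lambda/t)$ and $D=\rho(1+\mathcal O(b))$, so
$$\mathcal N(z_0)=(i\partial_t+\mathcal A)z_0+\mathcal O(b\lambda/t).$$
Now $(i\partial_t+\mathcal A)z_{\rm in}=i\partial_t(z_{\rm in}-\zeta)$ is $\mathcal O(b^{1/2}\lambda/t)$ for $s\le2s_1$. The same bound holds for $(i\partial_t+\mathcal A)Z=2\lambda^2Z_s/\rho$ when $s\ge s_1$.

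(b) For $s\le2s_1$ use $D\gtrsim\rho$, $|z|+s|z_s|\lesssim\lambda$, and $|z_s|\lesssim|\zeta'|\log(2+s/\lambda^2)$. For $s\ge2s_1$, both coefficients are $\mathcal O(b/\rho)=\mathcal O(b^{1/2}/t)$.

(c) Fix $R$. On $s\le R\lambda^2$ we have $z/\zeta\to1$ and $\lambda z_s\to0$, so this region contributes $o(1)$. Elsewhere $|\nabla\mathbf U[z]|\lesssim|z_s|+|z|/s$. By Hardy's inequality, the energy of each of the two maps on $R\lambda^2\le s\le r^2$ is at most $CR^{-1}+C\int_0^{r^2}|z_s|^2ds$. Let $R\to\infty$ and $r\to0$. $\square$

## 4. Proof of Theorem 1

Put
$$\mu=1-i\beta,\qquad c_0=e^{-8|\mu|},\qquad\theta_0=\tfrac14\arctan c_0,\qquad\Sigma=\{\tau\ne0:|\arg\tau|<\theta_0\}.$$
Lemma 4.2 below provides a constant $C_1\geq1$ that depends only on $\theta_0$. Set
$$M=150C_1,\qquad M'=2+120M,\qquad\nu=1-7|\mu|a.$$
Choose $a_0$ so that, for $0<a<a_0$,
$$\nu(M')^{-a}>\tfrac23,\qquad\delta:=\nu c_0^{-a}-1\in(0,\tfrac12). \tag{4.1}$$
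This is possible because $\delta=|\mu|a+O(a^2)$.

For small $c>0$, define on the part $|\arg\tau|\le2\pi$ of the Riemann surface of the logarithm
$$\zeta(\tau)=c\,e^{-\mu\tau^{-a}-\tau^a},\qquad h(\tau)=\int_0^\tau\zeta'(v)\big(1+2\log c-2v^{-a}-2v^a\big)\,dv.$$
For real $t>0$ we have $h'=\zeta'(1+\log\lambda^2)$.

Since $\operatorname{Re}(\mu\tau^{-a})\ge(1-2\pi|\mu|a)|\tau|^{-a}$,
$$|\zeta|+|h|\lesssim c|\log c|\,e^{-\nu|\tau|^{-a}}. \tag{4.2}$$
At infinity, $\zeta$ and $h'$ are $O(c|\log c|e^{-|\tau|^a/2})$.

In this section every power of $1/t$ is $\mathcal O(1)$. Also $|\zeta'|\approx\lambda'$ and $\lambda'/\lambda\approx t^{-1-a}\gg1/t$. Put $s_2=Mt^{1-a}$ and $\chi_2=\chi(s/s_2)$.

### 4.1. An explicit free wave

Let
$$I(y)=\int_0^y\frac{e^v-1}v\,dv,\qquad E(y)=2-e^{-y}-2ye^{-y}I(y)=1+y+O(y^2).$$
The operator $y\partial_y^2+y\partial_y+1$ annihilates $ye^{-y}$ and maps $E$ to $(1-2y)e^{-y}$. It follows that, for each fixed $\tau$, the function
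$$G(\tau;t,s)=\frac{\zeta(\tau)\big(E(y)-ye^{-y}\log s\big)+h(\tau)\,ye^{-y}}{2\pi i(\tau-t)},\qquad y=\frac{is}{\tau-t},$$
satisfies $PG=0$. Define $Z(t,s)=\oint G\,d\tau$, over a small positively oriented circle around $t$. Then $PZ=0$.

Deform the circle onto the two sides of the cut $it\mathbb R_+$. The arcs at zero and at infinity contribute nothing. Writing $[G](\tau)=G(e^{-2\pi i}\tau)-G(\tau)$, we get
$$Z=\int_0^{it\infty}[G]\,d\tau.$$
We also define the truncation
$$W=\int_{ic_0t}^{it\infty}[G]\,d\tau,$$
which is holomorphic for $(t,s)\in\Sigma^2$.

**Lemma 4.1.**

**(a)** On $s_1\le s\le t^2$,
$$Z=\zeta-i\zeta's(\log(s/\lambda^2)-2)+\mathcal O(\lambda s^2).$$

**(b)** For $t,s\in\Sigma$ with $|t|\le\min(1,|s|)$, and with $C$ independent of $c$,
$$|W|\le Cc|\log c|\min(|s|^{3/4},|s|^{-1}).$$

**(c)** On $t^2\le s\le1$, $Z-W=\mathcal O(\lambda^{1+\delta})$. For $s\ge t$ and every $\epsilon>0$,
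$$|(t\partial_t)^j(s\partial_s)^kPW|\lesssim\lambda^{1+\delta-\epsilon}/s.$$

**(d)** If $t',s\in\Sigma$, $|t'|\le2t$ and $t^3\le|s|\le4s_2(t)$, then $|W(t',s)|\lesssim\lambda(t)^{1/2}$.

*Proof.* (a) Use the circle $|\tau-t|=t^2$. On it $|y|\le1$ and $|\zeta|+|h|\lesssim t^{-C}\lambda$. Expand in $y$ and apply Cauchy's formula. The terms of order zero and one are $\zeta+is(\zeta'-\zeta'\log s+h')$.

(b) For $\operatorname{Re}y\ge0$ and $|y|\ge2$, integration by parts gives
$$I(y)=y^{-1}e^y(1+O(|y|^{-1}))+O(\log|y|).$$
On the contour defining $W$ we have $|\arg y|\le\pi/2-2\theta_0$ and $|\tau-t|\approx|\tau|$. Write $\log s=\log y+\log(i(t-\tau))$. The functions $E(y)-ye^{-y}\log y$ and $ye^{-y}$ are $O((1+|y|)^{-1})$ in this sector. They differ from their values at zero by $O(|y|^{3/4})$.

The jumps of $\zeta$ and $h$ decay faster than any power at zero and at infinity. Hence
$$|W|\lesssim c|\log c|\,|s|^{-1},\qquad|W(t,s)-W(t,0)|\lesssim c|\log c|\,|s|^{3/4}.$$
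Finally, $Z(t,0)=\zeta(t)$ and (4.2) give $|W(t,0)|\lesssim c|\log c|\,|t|$.

(c) The difference $Z-W$ is the integral over $|\tau|\le c_0t$. For real $t,s$ we have $\operatorname{Re}y\ge0$ there, so the kernels and their derivatives are bounded by powers of $1/t$. By (4.1) and (4.2), $|\zeta|+|h|\lesssim\lambda(t)^{1+\delta}$ on this segment. Derivatives of $\zeta$ and $h$ at its endpoint cost only powers of $1/t$.

Next, $PW$ is the boundary term $c_0[G](ic_0t;t,s)$. The sector bounds in (b) estimate it and its derivatives.

(d) Replace the two parts of the contour with $|\tau|\ge M't$ by the circle $|\tau|=M't$. On the new contour $|\zeta|+|h|\lesssim e^{-\frac23t^{-a}}$. The straight parts are estimated as in (b). On the circle $|y|\le t^{-a}/30$, and
$$|E(y)|+|ye^{-y}|\lesssim e^{3|y|}\le e^{t^{-a}/10}.$$
Since $\frac23-\frac1{10}>\frac12$, the bound follows. $\square$

### 4.2. The nonlinear correction for $s\ge s_2$

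Extend $\mathcal R$ to holomorphic functions by reading $\bar z$ as $\overline{z(\bar t,\bar s)}$. Define
$$v_0=0,\qquad v_{j+1}=i\int_0^t\big(s\partial_s^2v_j+\mathcal R(W+v_j)\big)\,dt'.$$
We estimate these iterates on shrinking discs, as in Nagumo's proof of the Cauchy–Kovalevskaya theorem, and stop after about $t^{-a}$ steps.

Fix $s_0>0$ and $0<t_1\le\min(1,s_0/2)$. Put
$$\Delta_d=\{|s-s_0|\le\tfrac12\theta_0(1-d)s_0\},\qquad B=s_0^{-1}\sup|W|^3,$$
where the supremum is over $s\in\Delta_0$ and $t\in\Sigma$ with $|t|\le t_1$. By Lemma 4.1(b), we can fix $c$ so small that $|W|\le\sqrt{s_0}/8$ on all such sets. In particular $B\le\sqrt{s_0}/8$.

**Lemma 4.2.** There is $C_1=C_1(\theta_0)$ such that, for $j\ge1$ and $0<d<1$,
$$\sup_{\Delta_d}|v_j-v_{j-1}|\le B\Big(\frac{C_1j|t|}{d^2s_0}\Big)^j$$
whenever $t\in\Sigma$, $|t|\le t_1$, and the fraction in parentheses is at most $1/2$.

*Proof.* Cauchy's estimate gives $|\mathcal R(W)|\le CB/(d^2s_0)$ on $\Delta_d$. This proves the case $j=1$.

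For functions bounded by $\sqrt{s_0}/4$ on $\Delta_{d'}$, the denominator in $\mathcal R$ has modulus at least $s_0/2$. On such functions, $s\partial_s^2+\mathcal R$ is Lipschitz from the supremum norm on $\Delta_{d'}$ to that on $\Delta_d$, $d>d'$, with constant $C(d-d')^{-2}s_0^{-1}$.

For the inductive step take $d'=d\sqrt{j/(j+1)}$, so that $d-d'\ge d/(2j+2)$. The previous bounds apply on $\Delta_{d'}$ and give $|v_l|\le B$ for $l\le j$. Integration in time yields
$$\sup_{\Delta_d}|v_{j+1}-v_j|\le\frac{4C(j+1)^2}{d^2s_0}\cdot\frac{|t|}{j+1}\cdot B\Big(\frac{C_1(j+1)|t|}{d^2s_0}\Big)^j.$$
Take $C_1\ge4C$. $\square$

For real $t$ and $s\ge s_2$, set
$$v=\sum_{j\ge1}\chi(jt^a/3)(v_j-v_{j-1}).$$
Apply Lemma 4.2 with $s_0=s$, $t_1=2t$ and $d=1/2$. For $j\le6t^{-a}$ the fraction is at most $48C_1/M<1/e$.

Near a given time, compare $v$ with $v_{j_0}$, where $j_0=\lfloor3t^{-a}\rfloor-1$ is held fixed. We have
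$$\mathcal N(W+v_{j_0})=PW+i\partial_t(v_{j_0}-v_{j_0+1}),\qquad e^{-j_0}\lesssim\lambda^3.$$
Cauchy's estimates in $t$ and $s$ therefore give
$$\begin{aligned}
|(t\partial_t)^j(s\partial_s)^kv|&\lesssim Bt/s,\\
|(t\partial_t)^j(s\partial_s)^k(\mathcal N(W+v)-PW)|&\lesssim B\lambda^3/t.
\end{aligned} \tag{4.3}$$
By Lemma 4.1, $B\lesssim\min(s^{5/4},s^{-4})$, and $B=O(\lambda^{3/2}/s)$ when $s\le2s_2$.

### 4.3. The first approximation

Let $\mathcal F^\alpha$ consist of the smooth functions $f$, defined for small $t>0$ and all $s\ge0$, such that $f=\mathcal O(\lambda^\alpha)$ on $s\le4$ and
$$\|\partial_t^jf/\bar x\|_{H^k(|x|>1)}\lesssim\lambda^{\alpha-\epsilon}\quad\text{for all }j,k\text{ and }\epsilon>0.$$
Let $\mathcal X^\alpha\subset\mathcal F^\alpha$ be the subspace on which also $f_s=\mathcal O(\lambda^\alpha)$ for $s\le4$.

Define
$$z_0=\chi_1z_{\rm in}+(1-\chi_1)\chi_2Z+(1-\chi_2)(W+v).$$
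The preceding estimates give
$$\begin{aligned}
z_0,\ \partial_sz_0&=\mathcal O(\lambda)&&(s\le t^2),\\
z_0&=\mathcal O(\lambda^{1/2})&&(t^2\le s\le2s_2),\\
|(t\partial_t)^j(s\partial_s)^kz_0|&\lesssim\min(s^{3/4},s^{-1})&&(s\ge s_2).
\end{aligned} \tag{4.4}$$
We claim that
$$\mathcal N(z_0)\in\mathcal F^{1+\delta}. \tag{4.5}$$

- For $s\le t^2$, use Lemmas 4.1(a) and 3.1(a), with $\vartheta=b^{1/2}$.
- For $t^2\le s\le2s_2$, we have $z_0=Z+\mathcal O(\lambda^{1+\delta})$, $PZ=0$ and $\mathcal R(z_0)=\mathcal O(\lambda^{3/2})$.
- For $s\ge2s_2$, use Lemma 4.1(c) and (4.3).

### 4.4. Inverting the linearized operator

Let $\mathcal L$ be the linearization at $z_0$. It maps $\mathcal X^\alpha$ to $\mathcal F^\alpha$.

**Lemma 4.3.** If $\alpha>1$ and $e\in\mathcal F^\alpha$, there is $\eta\in\mathcal X^\alpha$ with $\mathcal L\eta-e\in\mathcal F^{\alpha+1}$.

*Proof.* **Reduction.** By (3.1), (4.4) and the proof of Lemma 3.1(a), $\chi_2V_1=\mathcal O(\lambda)$. We may therefore discard the term $\chi_2V_1\eta_s$. Put
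$$\phi=\int_0^s(1-\chi_2)V_1\frac{ds'}{2s'},\qquad\eta=e^{-\phi}\psi.$$
The function $\phi$ vanishes for $s\le s_2$, and all $(t\partial_t)^j(s\partial_s)^k\phi$ are bounded. Multiplication by $e^{\pm\phi}$ preserves our classes.

The conjugated operator is $i\partial_t+\mathcal A+\mathcal V$, where
$$\mathcal V\psi=(V_2-i\phi_t-\mathcal A\phi-s\phi_s^2)\psi+V_3e^{\phi-\bar\phi}\bar\psi.$$
The coefficients of $\mathcal V$ are $\mathcal O(1)$. By (3.5) and (4.4),
$$|\mathcal V\psi|\lesssim(\lambda'\rho^{-1/2}+t^{-1})|\psi|. \tag{4.6}$$
It suffices to solve, for $f\in\mathcal F^\alpha$,
$$(i-\lambda)\psi_t+\mathcal A\psi+\mathcal V\psi=f,\qquad\psi\in\mathcal X^\alpha, \tag{4.7}$$
because the added term $\lambda\psi_t$ then lies in $\mathcal F^{\alpha+1}$.

With $r=\sqrt s$,
$$\mathcal A=\tfrac14\big(\partial_r^2+\tfrac3r\partial_r\big)-\frac r\rho\partial_r.$$
Thus (4.7) is a linear parabolic system for the radial function $\psi/\rho$ on $\mathbb R^4$. Its coefficients are smooth and bounded on compact time intervals.

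Replace $f$ by $(1-\chi(nt))f$, and solve with zero data at $t=1/n$. The solution satisfies $\psi/\rho\in C^\infty_tH^\infty(\mathbb R^4)$. These sources are bounded in $\mathcal F^\alpha$, so the estimates below are uniform in $n$. Arzelà–Ascoli will then give (4.7).

**Time derivatives.** Put
$$\|\psi\|^2=\int_0^\infty|\psi|^2\frac{s\,ds}{\rho^2},\qquad\mathcal D(\psi)=\int_0^\infty|\psi_s|^2\frac{s^2ds}{\rho^2}=-\langle\mathcal A\psi,\psi\rangle.$$
For every $\epsilon>0$,
$$\int_0^\infty\frac\lambda{\sqrt\rho}|\psi|^2\frac{s\,ds}{\rho^2}\le\epsilon\|\psi\|^2+C_\epsilon\lambda^2\mathcal D(\psi). \tag{4.8}$$
To prove this, scale to $\lambda=1$. If it failed, there would be a sequence with left side $1$, bounded norm, and $\mathcal D\to0$. By Rellich's theorem on $\mathbb R^4$, a subsequence converges locally in $L^2$ to a constant. The constant is zero, because $\|1\|=\infty$. Since $\rho^{-1/2}\to0$ at infinity, the left side tends to zero, a contradiction.

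Let $\psi_j=\partial_t^j\psi$. For $m\ge1$ we have $\partial_t^m(\lambda^2/\rho)=s\lambda^2\rho^{-2}\mathcal O(1)$. Also
$$\|s\lambda^2\rho^{-2}\psi_s\|^2\le\lambda^2\mathcal D(\psi).$$
Hence $\psi_j$ satisfies (4.7) with a source $f_j$ such that
$$\|f_j\|\le C_j\|\psi_j\|+C_{j,\epsilon}\lambda^{-\epsilon}\Big(\lambda^\alpha+\sum_{l<j}\big(\|\psi_l\|+\lambda\mathcal D(\psi_l)^{1/2}\big)\Big).$$
The weight $s/\rho^2$ decreases in $t$, so
$$\frac d{dt}\|\psi_j\|^2+\frac{2\lambda}{1+\lambda^2}\mathcal D(\psi_j)\le2\int|\mathcal V\psi_j||\psi_j|\frac{s\,ds}{\rho^2}+2\|f_j\|\|\psi_j\|.$$
Use (4.6), (4.8), $\lambda'\to0$ and $1/t=o(\lambda'/\lambda)$. On a time interval independent of $j$, we obtain
$$\frac d{dt}\|\psi_j\|^2+\lambda\mathcal D(\psi_j)\le\frac{\lambda'}\lambda\|\psi_j\|^2+\|f_j\|^2.$$
Multiply by $\lambda^{-2\gamma}$ and apply Gronwall's inequality. Induction on $j$ gives, for every $\gamma\in[\frac12,\alpha)$,
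$$\sup_t\lambda^{-2\gamma}\|\psi_j\|^2+\int\lambda^{1-2\gamma}\mathcal D(\psi_j)\,dt\le C_{j,\gamma}. \tag{4.9}$$

**Space derivatives.** Cover $\{r\le3\}\subset\mathbb R^4$ by a ball of radius $2\lambda$ and dyadic annuli, and rescale each piece to unit size. On each piece, (4.9) bounds the $L^2$ norms of all $\psi_j$ by $C\lambda^{\alpha-\epsilon}$. The operator $\rho\mathcal A$ is uniformly elliptic there, with uniformly smooth coefficients.

The differentiated equation expresses $\mathcal A\psi_j$ through $\partial_t^jf$, the $\psi_l$ and $\bar\psi_l$ with $l\le j+1$, and first spatial derivatives of the $\psi_l$ with $l<j$. Interior elliptic estimates thus gain one derivative at a time, for all $j$ together.

The same argument applies to $\psi_j/\rho$ on $r\ge1$, without rescaling. Smooth radial functions are smooth functions of $r^2$, with corresponding bounds. Hence $\psi\in\mathcal F^\alpha$. The equation now gives $\mathcal A\psi\in\mathcal F^\alpha$, and (3.3) gives $\psi\in\mathcal X^\alpha$. $\square$

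### 4.5. Conclusion

If $z-z_0\in\mathcal X^{1+\delta}$ and $\eta\in\mathcal X^\alpha$ with $\alpha\ge1+\delta$, then
$$\mathcal N(z+\eta)-\mathcal N(z)-\mathcal L\eta\in\mathcal F^{\alpha+\delta}. \tag{4.10}$$
Indeed, on $s\le4$ we have $z,z_s=\mathcal O(\rho^{1/2})$ and $D\gtrsim\rho$. The second derivatives of $\mathcal R$ with respect to $(z,\bar z,z_s)$ are therefore $\mathcal O(\rho^{-1/2})$, hence $\mathcal O(\lambda^{-1})$. Taylor's formula gives (4.10) there. On $s\ge1$, use the coordinate $w=z/\bar x$ and Sobolev product estimates.

By (4.5), Lemma 4.3 and (4.10), there are $\eta_m\in\mathcal X^{1+m\delta}$, $m\geq1$, such that
$$\mathcal N(z_0+\eta_1+\dots+\eta_m)\in\mathcal F^{1+(m+1)\delta}.$$
Form the Borel sum
$$z=z_0+\sum_m\chi(N_mt)\eta_m.$$
Here $N_m$ increases so fast that the first $m$ seminorms of the $m$-th term in $\mathcal X^{1+(m-1)\delta}$ are at most $2^{-m}$. Then $z-z_0\in\mathcal X^{1+\delta}$, and $\mathcal N(z)\in\mathcal F^\alpha$ for every $\alpha$.

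The map $U=\mathbf U[z]$ satisfies the first two hypotheses of Proposition 2.3 with $\omega=\lambda$. The third follows from (3.2), (3.5) and (4.4). Let $u$ be the resulting solution.

By dominated convergence, $W(t,s)$ has a limit $W(0,s)$ as $t\downarrow0$. Put $u^*=\mathbf U[W(0,\cdot)]$. Lemma 4.1(d), applied with $s_2(t)=|s|$, gives
$$|W(0,s)|\lesssim\exp\big(-c'|s|^{-a/(1-a)}\big)\quad\text{for small }s\in\Sigma,$$
with $c'>0$. Together with Lemma 4.1(b) and Cauchy's estimates, this shows that $u^*\in H^\infty_{-e_3}$, that $u^*+e_3$ vanishes to infinite order at the origin, and that $\|\nabla u^*\|_2\lesssim c|\log c|$. Choose $c$ so that this norm is below $\varepsilon$.

By (4.3) and (4.4), $U(t)\to u^*$ in $H^1(|x|>r)$ for every $r>0$. Lemma 3.1(c) then gives $\nabla(u-\mathbf U[\zeta]-u^*)\to0$ in $L^2$. Since
$$\zeta(t)=(1+o(1))\,c\,e^{-t^{-a}}e^{i\beta t^{-a}},$$
Theorem 1 follows. $\square$

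## 5. Proof of Theorem 2

Fix an integer $L\ge1$ and $c>0$. We first construct an approximate solution near $(t,s)=(0,0)$. Put
$$\delta=\tfrac18,\qquad\kappa=\frac{2L}{2L-1},\qquad\ell=\log(1/t),\qquad\sigma=t+s.$$

### 5.1. Free waves

Write $f\in S^\alpha$ if $|\partial_t^j\partial_s^kf|\lesssim\sigma^{\alpha-j-k}$ for all $j,k$ and small $\sigma$. Let $T_nF$ be the Taylor polynomial of $F$ of degree $n$ at $(0,0)$. If $PF=0$ near the origin, then $PT_nF=0$, because $P$ is homogeneous.

Suppose the functions $F_m$ are bounded in the Schwartz space of the closed quadrant. If $n<\alpha<n+1$, then
$$\sum_{m\ge0}2^{-m\alpha}(F_m-T_nF_m)(2^mt,2^ms)\in S^\alpha. \tag{5.1}$$
To see this, use Taylor's formula when $2^m\sigma$ is small. Otherwise, estimate $F_m$ and $T_nF_m$ separately. All the sums are geometric. The same pointwise argument works for $\alpha=n$ if the Taylor coefficients of degree $n$ are absolutely summable.

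For $n\geq 1$ define
$$\mathcal K_nq(t)=\int_{1+t^\delta}^\infty\frac{q(t\theta)\,d\theta}{\theta^n(\theta-1)}-\sum_{k=1}^n\int_0^1\frac{q(t\theta)}{\theta^k}\,d\theta.$$

**Lemma 5.1.** Let $n-1\le\gamma<n$. Suppose that $q(t)=0$ for $t\ge1$, that $|q^{(j)}|\lesssim t^{\gamma-j}$ for all $j$, and that $\int_0^1|q|t^{-n}dt<\infty$. Define
$$\mathcal Z_nq=-\int_t^\infty q(\tau)e^{is/(t-\tau)}d\tau+\int_0^\infty q(\tau)\,T_n\big[e^{is/(t-\tau)}\big]d\tau.$$
Then $P\mathcal Z_nq=0$ for $s>0$, and $\mathcal Z_nq$ obeys the $S^{\gamma+1}$ bounds for $s\ge t$. For $s\le t$,
$$\mathcal Z_nq=\int_0^tq-is\Big[q(t)\Big(\log\frac s{t^{1+\delta}}+c_*\Big)-\mathcal K_nq\Big]+O\Big(t^\gamma s\Big(t^\delta+\frac st\log\frac{2t}s\Big)\Big). \tag{5.2}$$
Here $c_*\in\mathbb C$ is an absolute constant. The remainder bound persists under all powers of $t\partial_t$ and $s\partial_s$.

*Proof.* For $g\in C_c^\infty([0,\infty))$ put $I[g](s)=\int_0^\infty g(y)e^{-is/y}dy$. Rescaling shows that $s\partial_sI[g]=I[(yg)']$. Integration by parts shows that $I[g]$ decays rapidly as $s\to\infty$.

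Next, for large $x$,
$$\int_0^x(e^{-i/y}-1)\,dy=-i\log x+ic_*+O(1/x),$$
which defines $c_*$. One integration by parts gives, as $s\to0$,
$$I[g]=\int g+is\Big[g(0)(\log s+c_*)+\int g'(y)\log y\,dy\Big]+O(s^2|\log s|). \tag{5.3}$$
The identity for $s\partial_sI$ shows that this expansion can be differentiated.

Decompose $q=\sum_m2^{-m\gamma}q_m(2^mt)$ by a dyadic partition of unity, with $q_m$ bounded in $C_c^\infty([\frac12,2])$. Put $F_m=-I[q_m(t+\cdot)](s)$.

The kernel $\mathbf 1_{t<\tau}e^{is/(t-\tau)}$ solves $PF=0$ in distributions on $s>0$, since it tends weakly to zero as $t\uparrow\tau$. Thus $PF_m=0$. The $F_m$ obey uniform Schwartz bounds away from the segment $\{s=0,\ \frac14\le t\le2\}$. The function $\mathcal Z_nq$ is the sum (5.1) with $\alpha=\gamma+1$. When $\alpha=n$, the integrability hypothesis gives the required summability. This proves the bounds for $s\ge t$.

For $s\le t$, apply (5.3) to the boundedly many $F_m$ with $2^mt\approx1$. The rest of the sum obeys the $S^{\gamma+1}$ bounds and can be expanded to first order in $s$. With $h=t^{1+\delta}$,
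$$\int_0^\infty q'(t+y)\log y\,dy=-q(t)\log h-\int_h^\infty\frac{q(t+y)}y\,dy+O(t^{\gamma+\delta}).$$
Also
$$T_n\big[e^{is/(t-\tau)}\big]=1-is\sum_{k=1}^nt^{k-1}\tau^{-k}+O(s^2),\qquad\frac1{\theta-1}-\sum_{k=1}^n\theta^{-k}=\frac1{\theta^n(\theta-1)}.$$
Substituting $\tau=t\theta$ gives (5.2). The integrals of $q(t\theta)\theta^{-k}$ over $1\le\theta\le1+t^\delta$ go into the remainder. $\square$

### 5.2. The equation for the scale

For $p=\zeta'$, put
$$\mu(t)=\log\frac{t^{1+\delta}}{|\zeta|^2}-2-c_*.$$
By (5.2), $\mathcal Z_Lp$ satisfies the matching condition (3.4), with $\vartheta=t^\delta$, provided that
$$\mu p+\mathcal K_Lp=0. \tag{5.4}$$

**Lemma 5.2.**

**(a)** There is a smooth $p$, supported in $t\le\frac12$, such that $\zeta=\int_0^tp$ solves (5.4) for small $t$, and
$$p=(cL+o(1))\,t^{L-1}\ell^{-\kappa},\qquad|(t\partial_t)^kp|\lesssim t^{L-1}\ell^{-\kappa}.$$
In particular, $\zeta=(c+o(1))\lambda_L(t)$.

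**(b)** Fix this $p$. Let $n\ge1$, $n-1<\gamma<n$, and suppose $|(t\partial_t)^kf|\lesssim t^\gamma$ for all $k$. There is $q$ with the same bounds, supported in $t\le\frac12$, such that $\xi=\int_0^tq$ satisfies, for small $t$,
$$\mu q-2p\operatorname{Re}(\xi/\zeta)+\mathcal K_nq=f. \tag{5.5}$$

*Proof.* Put $\Lambda=t\partial_t$. We will use
$$\Lambda\mathcal K_nq=\mathcal K_n\Lambda q-\delta(1+t^\delta)^{-n}q(t+t^{1+\delta}). \tag{5.6}$$

(a) For $\nu>1$ let $w_\nu=t^{L-1}\ell^{-\nu}\mathbf 1_{t\le1/2}$. Consider the integrals defining $\mathcal K_Lw_\nu$. The first equals $(\delta\ell+O(1))w_\nu$. The one with $k=L$ equals $\ell w_\nu/(\nu-1)$. The others are $O(w_\nu)$.

Set $p_0=cL\chi(4t)w_\kappa$ and $A=2L-1-\delta$. Since $1/(\kappa-1)=2L-1$, for small $t$ we have
$$\Lambda^k(\mathcal K_Lp_0+A\ell p_0)=O(w_\kappa).$$
For $k\ge1$ this uses (5.6) and $\Lambda^kp_0=(L-1)^kp_0+O(w_{\kappa+1})$.

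Seek $p=p_0+q$, where $q$ is continuous, is supported in $t\le2t_0$, and satisfies
$$\|q\|:=\sup|q|/w_{\kappa+1/2}\le1.$$
On this ball, for $t\le 2t_0$,
$$\mu=A\ell+O(\log\ell),\qquad|\mu[q_1]-\mu[q_2]|\lesssim\ell^{-1/2}\|q_1-q_2\|.$$
Consider the map
$$\mathcal Tq=-\chi(t/t_0)\Big(p_0+\frac{\mathcal K_L(p_0+q)}{\mu[q]}\Big).$$
As $t_0\to0$, we have $\|\mathcal T0\|\to0$, and the dependence through $\mu$ has Lipschitz constant $o(1)$. The operator $\chi(t/t_0)\mu^{-1}\mathcal K_L$ has norm at most
$$\frac{\delta+(\kappa-\frac12)^{-1}}{2L-1-\delta}+o(1)\le\frac{19}{21}+o(1).$$
So $\mathcal T$ is a contraction of the ball for small $t_0$. Its fixed point solves (5.4) for $t\le t_0$.

The iterates $q_m=\mathcal T^m0$ are smooth. Note that $\Lambda^k\mu$ involves only $k-1$ derivatives of $q$. By (5.6) and induction on $k$,
$$\|\Lambda^kq_{m+1}\|\le\tfrac{20}{21}\|\Lambda^kq_m\|+C_k,$$
with the same $t_0$ for all $k$. This proves the derivative bounds.

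(b) Use the norm $\|q\|=\sup t^{-\gamma}|q|$. Then
$$|\mathcal K_nq|\le(\delta\ell+C)t^\gamma\|q\|,\qquad|p\,\xi/\zeta|\le Ct^\gamma\|q\|.$$
Since $\delta/A\le1/7$, the map
$$q\mapsto\chi(t/t_1)\,\mu^{-1}\big(f+2p\operatorname{Re}(\xi/\zeta)-\mathcal K_nq\big)$$
is a contraction for small $t_1$. Derivatives are estimated as in (a). $\square$

### 5.3. A local solution to infinite order

Use this $\zeta$ in Section 3. Write $f\in\mathcal F^\alpha$ if, for small $\sigma$, all $j,k$ and all $\epsilon>0$,
$$|\partial_t^j\partial_s^kf|\lesssim\sigma^{\alpha-j-\epsilon}\rho^{-k}.$$
On $s\le t$ this means $f=\mathcal O(t^\alpha)$. Write $f\in\mathcal X^\alpha$ if also $f_s\in\mathcal F^{\alpha-1}$.

Put
$$z_0=\chi_1z_{\rm in}+(1-\chi_1)\mathcal Z_Lp\in\mathcal X^L.$$
Then
$$\mathcal N(z_0)\in\mathcal F^{L-1+\delta}. \tag{5.7}$$
For $s\le t$ this is Lemma 3.1(a). For $s\ge t$, $\mathcal N(z_0)=\mathcal R(z_0)$ has order $3L-2\ge L$.

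Let $\mathcal L$ be the linearization at $z_0$. It maps $\mathcal X^\alpha$ to $\mathcal F^{\alpha-1}$.

**Lemma 5.3.** Let $\alpha>L$ be a non-integer, and let $e\in\mathcal F^{\alpha'}$ with $\alpha'>\alpha-1$. There is $\eta\in\mathcal X^\alpha$ with $\mathcal L\eta-e\in\mathcal F^{\alpha-1+\delta}$.

*Proof.* Write $\equiv$ for equality modulo $\mathcal F^{\alpha-1+\delta}$. Let $\eta\in\mathcal X^\alpha$. On $s\le t$ we have
$$V_1=\mathcal O(b),\qquad z_0-\zeta=\mathcal O(\rho\lambda/t),\qquad\eta-\eta(t,0)=\mathcal O(\rho t^{\alpha-1}).$$
Since $b^{1/2}\le t^{1/2}$, formula (3.1) gives
$$\begin{aligned}
\mathcal L\eta&\equiv i\eta_t+\mathcal A\eta+\frac{4s\,\partial_sz_{\rm in}}{\rho^2}\operatorname{Re}\big(\bar\zeta\,\eta(t,0)\big)&&(s\le t),\\
\mathcal L\eta&\equiv P\eta&&(s\ge s_1).
\end{aligned} \tag{5.8}$$
For $s\ge t$ we have used that the linearization of $\mathcal R$ gains $2L-1\geq 1$ orders over $P$.

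**Step 1: the inner correction.** On $s\le t$ define
$$\eta^{(0)}=\mathcal A^{-1}e,\qquad\eta^{(k+1)}=-i\mathcal A^{-1}\partial_t\eta^{(k)}.$$
By (3.3), $\eta^{(k)}=\mathcal O(t^{\alpha'}\rho(\rho/t)^k)$. Form the Borel sum
$$\eta^I=\sum_k\chi(N_k\rho/t)\eta^{(k)},$$
with $N_k\ge8$ increasing sufficiently fast. This is legitimate because the cutoffs are $\mathcal O(1)$ uniformly in $N_k$. Then $\eta^I\in\mathcal X^\alpha$ and $\eta^I(t,0)=0$.

The error $e'=e-(i\partial_t+\mathcal A)\eta^I$ is $\mathcal O(t^{\alpha'}(\rho/t)^k)$ on $s\le t$, for every $k$. Therefore $e'\in S^{\alpha-1}$, and $e'=\mathcal O(t^N)$ on $s\le2s_1$ for every $N$. Subtracting the negligible term $\chi(2s/t)e'(t,0)$, we may assume that $e'(t,0)=0$. By (5.8), $\mathcal L\eta^I\equiv e-e'$.

**Step 2: the outer correction.** Near the origin, decompose
$$e'=\sum_m2^{-m(\alpha-1)}e_m(2^mt,2^ms).$$
Here the $e_m$ are uniformly smooth, are supported in $\frac12\le\sigma\le2$, and vanish at $s=0$. Solve $PF_m=e_m$ with $F_m=0$ for $t\ge2$.

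For $F_m/\bar x$, this is the free Schrödinger equation on $\mathbb R^2$ with a smooth, compactly supported, equivariant source. Hence the $F_m$ are uniformly Schwartz and $F_m(t,0)=0$.

The sum (5.1) gives $\eta^{II}\in S^\alpha$ with $P\eta^{II}=e'$. On $s\le t$,
$$\eta^{II}=sf(t)+\mathcal O(\rho^2t^{\alpha-2}),\qquad|(t\partial_t)^kf|\lesssim t^{\alpha-1}.$$

**Step 3: matching.** Solve (5.5) with right side $if$, $\gamma=\alpha-1$ and $n=\lfloor\alpha\rfloor$. Let $\eta_{\rm in}$ be the derivative of $z_{\rm in}$ with respect to $\zeta$ in the direction $\xi$. Differentiating $i\zeta'+\mathcal Az_{\rm in}=0$ gives
$$iq+\mathcal A\eta_{\rm in}+\frac{4s\,\partial_sz_{\rm in}}{\rho^2}\operatorname{Re}(\bar\zeta\xi)=0.$$
By (5.8), $\mathcal L\eta_{\rm in}\equiv0$ on $s\le2s_1$.

For $s_1\le s\le2s_1$,
$$\eta_{\rm in}=\xi-is\big[q(\log(s/\lambda^2)-2)-2p\operatorname{Re}(\xi/\zeta)\big]+\mathcal O(\lambda^2t^{\alpha-1}).$$
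Equations (5.2) and (5.5) therefore give
$$\eta_{\rm in}-\eta^{II}-\mathcal Z_nq=\mathcal O(st^{\alpha-1+\delta})$$
in this region. By (5.8), the function
$$\eta=\eta^I+\chi_1\eta_{\rm in}+(1-\chi_1)(\eta^{II}+\mathcal Z_nq)$$
has the required properties. $\square$

If $z-z_0\in\mathcal X^{L+\delta/2}$ and $\eta\in\mathcal X^\alpha$ with $\alpha\ge L+\delta/2$, then
$$\mathcal N(z+\eta)-\mathcal N(z)-\mathcal L\eta\in\mathcal F^{\alpha-1+\delta/2}. \tag{5.9}$$
For $s\ge t$ this follows by counting orders. For $s\le t$, put $X=z/\lambda$ and $Y=tz_s/\lambda$, so that
$$\mathcal R(z)=\frac\lambda t\cdot\frac{2\bar XY(X-sY/t)}{s/\lambda^2+|X|^2}.$$
Here $X,Y=\mathcal O(1)$ and the denominator is bounded below. Taylor's formula gives (5.9).

Choose an irrational $\alpha_0\in(L+\delta/2,L+\delta)$, and put $\alpha_m=\alpha_0+m\delta/4$. By (5.7), Lemma 5.3 and (5.9), there are $\eta_m\in\mathcal X^{\alpha_m}$ such that
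$$\mathcal N(z_0+\eta_0+\dots+\eta_m)\in\mathcal F^{\alpha_m-1+\delta/2}.$$
A Borel sum $z=z_0+\sum_m\chi(N_m\sigma)\eta_m$ then satisfies
$$z-z_0\in\mathcal X^{L+\delta/2},\qquad\mathcal N(z)\in\bigcap_\alpha\mathcal F^\alpha.$$

Consequently $V=\mathbf U[z]$ has the following properties for small $\sigma$.

1. It is smooth up to $t=0$ except at $x=0$, and each derivative is bounded by a power of $1/\sigma$.
2. Its residual $\mathcal E(V)$, with all derivatives, is $O(\sigma^N)$ for every $N$.
3. We have $|\mathcal H(V)|\lesssim1/t$. For $s\le t$ use (3.5). For $s\ge t$ use $|V_3|\lesssim s^{2L-2-\epsilon}$.
4. Lemma 3.1(c) applies, because $|z_s|\lesssim\sigma^{-\epsilon}$.
5. The map $V(0,\cdot)$ is Lipschitz with value $-e_3$ at the origin, because $|z(0,s)|/s+|z_s(0,s)|\lesssim1$.

Finally,
$$\mathcal Z_Lp(0,s)=-\int_0^\infty p(\tau)\Big(e^{-is/\tau}-\sum_{k=0}^L\frac{(-is/\tau)^k}{k!}\Big)d\tau.$$
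Every contribution is $O(s^L|\log s|^{-\kappa})$, except that of $k=L$ on $\tau\le s$. Hence
$$z(0,s)=(1+o(1))\frac{(-is)^L}{L!}\,cL(2L-1)\,|\log s|^{-1/(2L-1)}. \tag{5.10}$$

### 5.4. Gluing into an arbitrary map

Apply the construction with $(L,c)=(L_j,c_j)$, obtaining $V^{(j)}$, and put
$$V_j(t,x)=O_jV^{(j)}(t,A_j(x-x_j)).$$
These transformations are symmetries of the flow. Let $\Pi(v)=v/|v|$. For small $r_0$, and then small $t$, define
$$U^0=\Pi\Big(\varphi+\sum_j\chi(|x-x_j|/r_0)(V_j-\varphi)\Big),\qquad u^*=U^0(0).$$
This is well defined, because $V_j$ and $\varphi$ are both close to $\varphi(x_j)$ on the transition annuli.

By property 5, $u^*$ is Lipschitz uniformly in $r_0$. It equals $\varphi$ outside the balls $B(x_j,2r_0)$. Hence $\|u^*-\varphi\|_{H^1}=O(r_0)$. Formula (5.10) gives (1.2).

It remains to correct the residual away from the $x_j$. Let $\sum_kt^ku_k(x)/k!$ be the formal power series solution with $u_0=u^*$, defined for $x\ne x_j$. It has unit length as a formal series. Put
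$$d_k=u_k-\partial_t^kU^0(0).$$
By repeated differentiation of the equation, $d_k$ is a sum of products of derivatives of $U^0$ and $\mathcal E(U^0)$ at $t=0$. Each product contains at least one factor of the second kind. Properties 1 and 2 show that $d_k$ extends to an $H^\infty$ function that vanishes to infinite order at every $x_j$. Also $d_0=0$.

Choose $N_k$ increasing so fast that
$$d=\sum_k\chi(N_kt)\,t^kd_k/k!$$
is smooth up to $t=0$ with values in $H^\infty$. All derivatives of $d$ vanish on the lines $x=x_j$. Set
$$U=\Pi(U^0+d).$$
By property 1, $U-U^0$ is smooth up to $t=0$ and vanishes to infinite order on these lines. Thus $\mathcal E(U)$ extends smoothly to $t=0$ with values in $H^\infty$.

Away from the $x_j$, the Taylor series of $U$ at $t=0$ is the formal solution. Therefore all time derivatives of $\mathcal E(U)$ vanish at $t=0$, and
$$\|\mathcal E(U)\|_2\lesssim_Nt^N\quad\text{for every }N.$$
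Properties 1 and 3 give $\|U-\mathbf p\|_{H^k}\lesssim t^{-C_k}$ and $\|\mathcal H(U)\|_\infty\lesssim1/t$.

Proposition 2.3, with $\omega=t$, yields an exact solution $u$ with $u-U=O(t^N)$ in every $H^k$, for every $N$. It converges to $u^*$ in every $H^k$ away from the $x_j$. Near each $x_j$, property 4 and $\zeta=(c_j+o(1))\lambda_{L_j}(t)$ give the stated decomposition in the energy norm. This proves Theorem 2. $\square$
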